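\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\newtcolorbox{defbox}[1]{colback=gray!4,colframe=gray!50,colbacktitle=gray!22,coltitle=black,boxrule=0.6pt,fonttitle=\bfseries,title={#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\ucr}{\operatorname{cr}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Kos}{\mathcal K}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Harary--Hill and Zarankiewicz in every dimension]{The Harary--Hill and Zarankiewicz constants in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
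\subjclass[2020]{05C10, 05E45, 52C35, 55M20}
\keywords{crossing number, simplicial complex, Harary--Hill conjecture, van Kampen--Flores theorem, polynomial method}

\begin{abstract}
The Harary--Hill conjecture, proved in 2026, has an analogue for the complete $d$-dimensional complex on $n$ vertices drawn in $\R^{2d}$. The predicted crossing number is $Z_d(n)=\binom{\floor{n/2}}{d+1}\binom{\floor{(n-1)/2}}{d+1}$. For $d\ge2$ even the leading constant was unknown, also for geodesic drawings on the sphere. We prove that for each fixed $d$ every continuous drawing has at least $(1-O(n^{-2}))Z_d(n)$ crossing pairs of faces. We also show that Zarankiewicz's formula extends to complete $(d+1)$-partite complexes, exactly when all parts have even size and asymptotically in general. Both results follow from a Borsuk--Ulam theorem for dense subcomplexes of a join, which we prove by the polynomial method.
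\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a finite simplicial complex of dimension $d\ge1$. A \emph{drawing} of $\Gamma$ is a continuous map $\Gamma\to\R^{2d}$. Two $d$-faces \emph{cross} if they have no common vertex and their images meet. The \emph{crossing number} $\ucr(\Gamma)$ is the least number of crossing pairs in a drawing of $\Gamma$.

One may instead count the double points of a generic drawing, or allow only geodesic drawings on the sphere $S^{2d}$. Neither change can lower the minimum~\cite{HNS}. Our upper bounds come from geodesic drawings, so our results on $\ucr$ hold for these two variants as well.

\subsection{The Harary--Hill conjecture in higher dimensions}

Let $K_n^d$ be the complex whose faces are the subsets of $[n]=\{1,\dots,n\}$ with at most $d+1$ elements. Thus $K_n^1$ is the complete graph. Hubard, Ndiaye and Sol\'e-Pi~\cite{HNS} recently extended the Harary--Hill problem~\cite{HH} to these complexes, and showed that $\ucr(K_n^d)$ is at most
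\[
Z_d(n):=\binom{\floor{n/2}}{d+1}\binom{\floor{(n-1)/2}}{d+1}.
\]
For $d=1$ this is Hill's number. The higher-dimensional Harary--Hill conjecture, in the form that we consider, says that this bound is tight.

\begin{conjecture}\label{con:hill}
For all $d\ge1$ and $n\ge 2d+3$ we have $\ucr(K_n^d)=Z_d(n)$.
\end{conjecture}

The case $n=2d+3$ is the van Kampen--Flores theorem~\cite{vK,Flores}. The case $d=1$ was proved by OpenAI~\cite{OA1} for the usual crossing number, and by Schaefer and \v Stefankovi\v c~\cite{SS} for the variant used here.

\subsection{Our main results}

We do not prove the exact formula. We prove that its two leading terms are correct in every dimension.

\begin{theorem}\label{thm:complete}
Let $d\ge1$, $m=d+1$ and $n\ge 2d+3$. Then
\[
\frac{(n/2)^{2m}-m^2(n/2)^{2m-1}}{(m!)^2}\ \le\ \ucr(K_n^d)\ \le\ Z_d(n).
\]
In particular, for fixed $d$ we have $\ucr(K_n^d)=(1-O(n^{-2}))Z_d(n)$, and
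\[
\lim_{n\to\infty}\frac{\ucr(K_n^d)}{\binom n{2m}}=\frac1{4^m}\binom{2m}m .
\]
\end{theorem}

So Hill's constant $3/8$ becomes $5/16$ for triangles in $\R^4$, and $35/128$ for tetrahedra in $\R^6$.

The counterpart of a complete bipartite graph is the join $[n_1]*\dots*[n_m]$, whose facets contain one vertex from each of $m$ disjoint sets of sizes $n_1,\dots,n_m$. Here we also obtain exact values.

\begin{theorem}\label{thm:partite}
Let $m\ge2$ and $n_1,\dots,n_m\ge2$. Then
\[
\prod_{i=1}^m\frac{n_i(n_i-2)}4\ \le\ \ucr([n_1]*\dots*[n_m])\ \le\ \prod_{i=1}^m\Big\lfloor\frac{n_i}2\Big\rfloor\Big\lfloor\frac{n_i-1}2\Big\rfloor .
\]
In particular, both bounds are equalities if all the $n_i$ are even.
\end{theorem}

The method also applies when the ambient dimension is odd.

\begin{theorem}\label{thm:odd}
Fix $m\ge2$. For a continuous map $K_n^m\to\R^{2m-1}$, count the pairs formed by an $m$-face and an $(m-1)$-face that have no common vertex and whose images meet. The minimum of this count over all maps is
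\[
\Big(\frac1{4^m}\binom{2m+1}m+O(n^{-1})\Big)\binom n{2m+1}.
\]
\end{theorem}

As a consequence we settle the spherical form of Sylvester's problem for balanced Radon partitions.

\begin{corollary}\label{cor:sylvester}
Let $D\ge2$, and let $\nu$ be a probability measure on $S^D$ that vanishes on every great $(D-1)$-sphere. Take $D+2$ independent $\nu$-random points, and consider their linear dependence, which is almost surely unique up to scaling. The probability that its numbers of positive and negative coefficients differ by at most one is minimized when $\nu$ is uniform.
\end{corollary}

\subsection{Background}

\subsubsection{Constructions}
Moon~\cite{Moon} noticed that a random geodesic drawing of the complete graph attains Hill's number asymptotically. Wendel's argument~\cite{Wendel} gives the same in every dimension, with the constant of Theorem~\ref{thm:complete}. The upper bounds in Theorems~\ref{thm:complete} and~\ref{thm:partite} go back to~\cite{HNS}, and we include short proofs. Our contribution is the lower bounds.

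\subsubsection{Lower bounds for $d\ge2$}
The bounds in~\cite{HNS} come from averaging the van Kampen--Flores theorem. They give $1/(2d+3)$ for the limit in Theorem~\ref{thm:complete}, which is $1/7$ for $d=2$. For $m$ parts of size $n$ they give $(6^{-m}-o(1))n^{2m}$, where the correct value is $(4^{-m}+o(1))n^{2m}$. We are not aware of better bounds. Wagner and Wild~\cite{WW} bound crossing numbers of general complexes through the coboundary expansion of the deleted join.

For geodesic drawings, the limit in Theorem~\ref{thm:complete} was obtained in~\cite{HNS} assuming the conjecture of Eckhoff, Linhart and Welzl on levels in arrangements. Streltsova and Wagner~\cite{SW} proved the case of that conjecture that corresponds to $d=1$, and deduced Corollary~\ref{cor:sylvester} for $D=2$.

\subsubsection{The polynomial method}
The planar theorems of OpenAI~\cite{OA1,OA2} have been explained and extended by Balko~\cite{Balko}, Salazar~\cite{Salazar}, and Schaefer and \v Stefankovi\v c~\cite{SS}. From~\cite{OA1}, as presented in~\cite{Salazar}, we take two ideas: to count polynomials whose degree is about half the number of vertices, and to turn products of such polynomials into cycles by interpolation weights. From~\cite{SS} we take the use of algebraically independent labels in characteristic two. Products of a polynomial with its mirror image also occur there. The passage from drawings to antipodal maps is the standard deleted join method~\cite{Mat}. We do not use any of the planar theorems.

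\section{A Borsuk--Ulam theorem and its consequences}\label{sec:main}

\subsection{The theorem}

All our lower bounds follow from one statement, which does not mention drawings.

\begin{defbox}{Setting}
\begin{itemize}
\item $W_1,\dots,W_k$ are disjoint sets of size $N$, where $k\ge2$, and $W$ is their union. A \emph{facet} is an element $\sigma=(w_1,\dots,w_k)$ of $W_1\times\dots\times W_k$, regarded as a simplex of $W_1*\dots*W_k$.
\item $s$ is an involution of $W$ without fixed points that permutes the sets $W_i$. We write $sW_i=W_{s(i)}$, and we allow $s(i)=i$.
\item $X$ is a set of facets, and $\Sigma$ is the union of the closed facets that are not in $X\cup sX$.
\item $\F$ is the algebraic closure of $\F_2$, and $\K=\F(z_w:w\in W)$, where the $z_w$ are indeterminates.
\end{itemize}
\end{defbox}

All polynomials are in $\K[x]=\K[x_1,\dots,x_k]$, and \emph{degree at most $a$} always means degree at most $a$ in each variable. A map $g$ from $\Sigma$ to a sphere is \emph{odd} if it is continuous and $g\circ s=-g$.

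\begin{theorem}\label{thm:BU}
Fix $k\ge2$ and $0<\eta<1/2$, and let $N$ be sufficiently large in terms of $k$ and $\eta$. Suppose that some nonzero polynomial of degree at most $(\frac12-\eta)N$ vanishes at $(z_{w_1},\dots,z_{w_k})$ for every $(w_1,\dots,w_k)\in X$. Then there is no odd map $\Sigma\to S^{k-2}$.
\end{theorem}

By counting coefficients, the hypothesis holds whenever $|X|\le(\frac12-\eta)^kN^k$. The constant $\frac12$ is best possible. Indeed, suppose that $s$ exchanges two halves of each $W_i$, and let $X$ be the product of one half from each. Then $\Sigma$ maps equivariantly to the boundary of the $k$-dimensional cross-polytope with two opposite facets removed, and this space has an odd map to $S^{k-2}$.

\subsection{From drawings to odd maps}

In our applications each $w\in W$ has a \emph{base}, which is a vertex of a complex $\Gamma$, and a \emph{sign}. The involution $s$ keeps bases and reverses signs. For a facet $\sigma$, we let $\sigma^+$ and $\sigma^-$ be the sets of bases of its positive and negative vertices.

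\begin{lemma}\label{lem:oddmap}
Let $f:\Gamma\to\R^{k-2}$ be continuous. Suppose that for every facet $\sigma\notin X\cup sX$ the sets $\sigma^+$ and $\sigma^-$ are faces of $\Gamma$ with disjoint images. Then there is an odd map $\Sigma\to S^{k-2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:oddmap}]
Take a point in such a facet $\sigma$, and let $\lambda^+$ and $\lambda^-$ be the sums of its barycentric coordinates on the positive and negative vertices. If $\lambda^\pm\ne0$, then passing to bases and dividing by $\lambda^\pm$ gives a point $p^\pm$ of the face $\sigma^\pm$. Send the point to
\[
\lambda^+\,(1,f(p^+))-\lambda^-\,(1,f(p^-))\in\R^{k-1},
\]
omitting a term if its coefficient is zero. This map is continuous, and $s$ changes its sign. A zero would force $\lambda^+=\lambda^-=\frac12$ and $f(p^+)=f(p^-)$, which is excluded. So we can normalize it.
\end{proof}

\subsection{The lower bounds}

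We replace each vertex $v$ of $\Gamma$ by many signed copies $(v,j,\pm)$, and $s$ changes the last entry. We say that $(v,j,+)$ \emph{clashes} with $(v,j',-)$ if $j\le j'$. If a positive and a negative vertex have the same base, then either they clash or their images under $s$ do.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:partite}]
We may assume that all $n_i\ge3$. Take a drawing with $c$ crossing pairs, and list each pair in one of its two orders. Let $k=2m$, so that the drawing is a map to $\R^{k-2}$, and let $N$ be a large common multiple of the $n_i$. Let $W_i$ and $W_{m+i}$ consist of $N/n_i$ positive and $N/n_i$ negative copies, respectively, of each vertex in the $i$th part.

Let $X$ consist of the facets that contain a clash, together with the facets $\sigma$ for which $(\sigma^+,\sigma^-)$ is on our list. If $\sigma\notin X\cup sX$, then $\sigma^+$ and $\sigma^-$ have no common vertex and do not cross. So Lemma~\ref{lem:oddmap} gives an odd map $\Sigma\to S^{k-2}$.

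Let $a=\floor{(\frac12-\eta)N}$. The polynomials in $x_i,x_{m+i}$ of degree at most $a$ that vanish at all clashing pairs of $W_i\times W_{m+i}$ form a space of dimension at least
\[
(a+1)^2-n_i\binom{N/n_i+1}2=\Big(\big(\tfrac12-\eta\big)^2-\frac1{2n_i}+o(1)\Big)N^2 .
\]
This is positive for small $\eta$ and large $N$. The tensor product of these $m$ spaces vanishes at every facet with a clash. The remaining facets of $X$ impose $c\prod_i(N/n_i)^2$ linear conditions. By Theorem~\ref{thm:BU} these conditions have no nonzero solution when $N$ is large. Letting $N\to\infty$ and then $\eta\to0$, we obtain
\[
c\ \ge\ \prod_{i}n_i^2\Big(\frac14-\frac1{2n_i}\Big)=\prod_i\frac{n_i(n_i-2)}4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:complete} and~\ref{thm:odd}]
Let $k=2m$ for Theorem~\ref{thm:complete} and $k=2m+1$ for Theorem~\ref{thm:odd}, and put $r=n/2$. Take a map to $\R^{k-2}$ in which $c$ pairs are counted. By compactness, a small perturbation creates no new pair. So by general position we may assume that two faces with no common vertex, and with fewer than $k$ vertices in total, have disjoint images.

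Let $N$ be a large multiple of $2n$, and let $a=\floor{(\frac12-\eta)N}$. For each $i\le m$, let $W_i$ and $W_{m+i}$ consist of $N/n$ positive and $N/n$ negative copies of each $v\in[n]$, with different $i$ using disjoint sets of copies. As before, $s$ exchanges $W_i$ and $W_{m+i}$.

Suppose first that $k=2m$, and define $X$ as in the previous proof. Again Lemma~\ref{lem:oddmap} applies. To make a polynomial of degree at most $a$ vanish at all facets that contain a given clashing pair, we require it to vanish identically in the other $k-2$ variables. This costs $(a+1)^{k-2}$ conditions. Clashes occur between $m^2$ pairs of parts. So Theorem~\ref{thm:BU} gives, for large $N$,
\[
(a+1)^k\le m^2n\binom{N/n+1}2(a+1)^{k-2}+c\,(m!)^2(N/n)^k .
\]
Divide by $(N/n)^k$, let $N\to\infty$, and then let $\eta\to0$. We obtain $r^k\le m^2r^{k-1}+c\,(m!)^2$, as required.

Now suppose that $k=2m+1$. Let $W_k$ consist of $N/2n$ copies of each sign of each $v\in[n]$, with $sW_k=W_k$. List each counted pair with its larger face first. Let $X$ consist of the facets with a clash among their first $2m$ vertices, the facets whose last vertex is positive and has the same base as a negative vertex, and the facets $\sigma$ with $(\sigma^+,\sigma^-)$ on the list. Lemma~\ref{lem:oddmap} applies. After the same normalization, these three kinds of facets cost $m^2r^{k-1}$, $mr^{k-1}$ and $c\,m!\,(m+1)!/2$ conditions. Hence
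\[
c\ \ge\ \frac{2\big(r^k-m(m+1)r^{k-1}\big)}{m!\,(m+1)!},
\]
which has the form stated in Theorem~\ref{thm:odd}.
\end{proof}

\subsection{The upper bounds}

Vectors in general position in $\R^{k-1}$ give a geodesic map to $S^{k-2}$. For our complexes this map misses a point, so it is also a map to $\R^{k-2}$. Two disjoint faces with $k$ vertices in total meet exactly when they are the positive and negative parts of the linear dependence among their vertices. Put $\gamma(t)=(1,t,\dots,t^{k-2})$. For $t_1<\dots<t_k$, the dependence among $\gamma(t_1),\dots,\gamma(t_k)$ has alternating signs.

For complete complexes, place $i\in[n]$ at $(-1)^i\gamma(i)$. For vertices $i_1<\dots<i_k$, the sign of the $j$th coefficient is given by the parity of $i_j-j$. The numbers $i_j-j$ form an arbitrary multiset of size $k$ in $\{0,\dots,n-k\}$. If $k=2m$, then exactly $Z_d(n)$ such multisets have $m$ even and $m$ odd elements. This proves the upper bound in Theorem~\ref{thm:complete}. Expanding $Z_d(n)$ shows that it differs from the lower bound by $O(n^{2m-2})$. If $k=2m+1$, then $(2+O(n^{-1}))(n/2)^k/(m!\,(m+1)!)$ multisets have $m$ or $m+1$ even elements, which completes the proof of Theorem~\ref{thm:odd}.

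For joins, let $k=2m$. Place the parts one after another along $\gamma$, and multiply $\floor{n_i/2}$ of the vectors in the $i$th part by $-1$. A set with two vertices in each part contains one crossing pair if in each part both vertices received the same sign, and contains none otherwise. Since $\binom{\floor{n/2}}2+\binom{\lceil n/2\rceil}2=\floor{\frac n2}\floor{\frac{n-1}2}$, this proves the upper bound in Theorem~\ref{thm:partite}.

\begin{proof}[Proof of Corollary~\ref{cor:sylvester}]
Apply Theorem~\ref{thm:complete} or~\ref{thm:odd} to the geodesic map given by $n$ independent $\nu$-random points, take expectations, and let $n\to\infty$. The resulting bound is the probability that $D+2$ independent fair signs are balanced. For the uniform measure the signs of the dependence, taken with a random overall sign, are independent and fair, since each point may be replaced by its antipode.
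\end{proof}

\section{An outline of the proof of Theorem~\ref{thm:BU} (optional)}

Suppose that $P$ vanishes on $X$. Its mirror image $sP$ should vanish on $sX$. Then $P\cdot sP$ has degree less than $N$ and vanishes on $X\cup sX$, and interpolation turns it into chains in $\Sigma$.

There is a difficulty. If $w$ and $sw$ carry the same label, as they do in the planar proofs, then these chains are symmetric, but we need $P$ to be nonzero somewhere on the fixed subspace of $s$. In the planar proofs one deals with vanishing along a diagonal by dividing by its equation. Here the fixed subspace can have large codimension, and no division is available. If $w$ and $sw$ carry independent labels, then we can arrange that $P(0)=1$, but now $P$ and $sP$ belong to different labellings.

We keep the labels independent, and we let the labelling vary over a sphere so that antipodal points carry mirror labellings. Nearby labellings differ in a bounded number of labels, and passing from one to another costs a bounded increase in degree. The main task is to choose the polynomials coherently over the whole sphere without letting these costs add up. The obstructions lie in the homology of a Koszul complex. We show that only a bounded number of independent classes survive a long increase in degree. By the pigeonhole principle the surviving classes then form a local system, and on a sphere the obstructions vanish.

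\section{Reducing Theorem~\ref{thm:BU} to two propositions}\label{sec:reduction}

From now on we assume the hypotheses of Theorem~\ref{thm:BU}. All chain complexes are over $\K$, so there are no signs.

\subsection{Koszul complexes}

Let $\Lambda=\K[e_1,\dots,e_k]/(e_1^2,\dots,e_k^2)$. It has the basis $e_J=\prod_{i\in J}e_i$ for $J\subseteq[k]$, and it is graded by $|J|$. Let $\partial$ be the derivation of $\Lambda$ with $\partial e_i=1$ for all $i$. Then $\partial^2=0$.

\begin{defbox}{The complex $\Kos(V)$}
Let $V$ be a vector space with $k$ distinguished subspaces $V_1,\dots,V_k$. Put $V_J=\bigcap_{i\in J}V_i$ and $V_\emptyset=V$. We let
\[
\Kos(V)=\bigoplus_{J\subseteq[k]}V_J\,e_J ,
\]
which is a subcomplex of $V\otimes\Lambda$.
\end{defbox}

\begin{observation}\label{obs:null}
A linear map $\varphi:V\to V'$ with $\varphi(V_i)\subseteq V_i'$ for all $i$ induces a chain map $\Kos(V)\to\Kos(V')$. If moreover $\varphi(V)\subseteq V_i'$ for some $i$, then this chain map is null-homotopic.
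\end{observation}

Indeed, $ve_J\mapsto\varphi(v)e_ie_J$ is a null-homotopy.

\begin{defbox}{The complex $\Kos^a(I)$}
Let $I$ be an ideal of $\K[x]$. We let $\Kos^a(I)=\Kos(V)$, where $V$ consists of the polynomials in $I$ of degree at most $a$, and $V_i$ consists of those divisible by $x_i$. Its total homology is denoted by $H^a(I)$. Its augmentation sends $P\in V$ to $P(0)$.
\end{defbox}

If $a\le b$ and $I\subseteq I'$, then inclusion induces a \emph{natural map} $H^a(I)\to H^b(I')$. For $\xi\in\F^k$ we define $\Kos_\xi^a(I)$ and $H_\xi^a(I)$ in the same way, with $x_i-\xi_i$ in place of $x_i$.

\begin{observation}\label{obs:mult}
If $G$ has degree at most $b-a$, then multiplication by $G$ induces $G(\xi)$ times the natural map $H_\xi^a(I)\to H_\xi^b(I)$.
\end{observation}

To see this, expand $G$ in monomials in the $x_i-\xi_i$, and apply Observation~\ref{obs:null} to each nonconstant term.

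\subsection{A sphere of labellings}

A \emph{labelling} is a map $t:W\to\K$ obtained from $w\mapsto z_w$ by exchanging the two values on some of the orbits $\{w,sw\}$. For a facet $\sigma=(w_1,\dots,w_k)$ we write $t(\sigma)=(t(w_1),\dots,t(w_k))$. We let $I(t)$ be the ideal of polynomials that vanish at $t(\sigma)$ for all $\sigma\in X$.

For each orbit $\{w,sw\}$ choose a great $(k-1)$-sphere in $S^k$, called the \emph{wall} of $w$ and of $sw$, and call one of its two sides positive. Choose the walls generically, so that no point lies on more than $k$ of them.

Fix a centrally symmetric triangulation $\mathcal T$ of $S^k$. Its simplices are taken to be closed, and $\St(\tau)$ is the union of the simplices that contain $\tau$. By compactness we can take $\mathcal T$ so fine that each $\St(\tau)$ meets at most $k$ walls.

\begin{defbox}{Settled vertices and the ideals $I(\tau)$}
A vertex $w\in W$ is \emph{settled} on a subset of $S^k$ if its wall misses that subset. If $w$ is settled on a simplex $\tau$, we put $t_\tau(w)=z_w$ if $\tau$ lies on the positive side of the wall, and $t_\tau(w)=z_{sw}$ otherwise.

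\smallskip
We let $I(\tau)$ be the ideal of polynomials that vanish at $t_\tau(\sigma)$ for every $\sigma\in X$ all of whose vertices are settled on $\tau$.
\end{defbox}

We record three immediate facts.
\begin{itemize}
\item At most $2k$ vertices are not settled on $\St(\tau)$.
\item If $\tau'\subseteq\tau$, then $t_{\tau'}$ extends $t_\tau$, and so $I(\tau')\subseteq I(\tau)$.
\item We have $t_{-\tau}(w)=t_\tau(sw)$ whenever $w$ is settled on $\tau$.
\end{itemize}

We let $C$ be the simplicial chain complex of the $(k-1)$-skeleton of $\mathcal T$, and we write $s$ also for the antipodal involution of $C$.

\subsection{The two propositions}

\begin{proposition}\label{pro:family}
There are an integer $a$ with $2a+1\le N-2k$ and an augmentation-preserving chain map $\Phi:C\to\Kos^a(\K[x])$ such that $\Phi(\tau)\in\Kos^a(I(\tau))$ for every simplex $\tau$ of dimension at most $k-1$.
\end{proposition}

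The second proposition uses the cubical subdivision of $\Sigma$. It has one cell $[\pi,\sigma]$ for each pair of faces $\emptyset\ne\pi\subseteq\sigma$. This cell is a cube of dimension $|\sigma\setminus\pi|$, whose vertices are the barycenters of the faces between $\pi$ and $\sigma$. In the cellular chain complex $C(\Sigma)$ we have
\begin{equation}\label{eq:cube}
\partial[\pi,\sigma]=\sum_{w\in\sigma\setminus\pi}\big([\pi\cup w,\sigma]+[\pi,\sigma\setminus w]\big).
\end{equation}

\begin{proposition}\label{pro:product}
If $a$ and $\Phi$ are as in Proposition~\ref{pro:family}, then there is an augmentation-preserving chain map $C\to C(\Sigma)$ that commutes with $s$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:BU}, assuming Propositions~\ref{pro:family} and~\ref{pro:product}]
This is the usual homological proof of the Borsuk--Ulam theorem (compare~\cite{Walker}). Suppose that there is an odd map $\Sigma\to S^{k-2}$. Then $s$ acts freely on $\Sigma$. Give $S^{k-2}$ the cell structure with two cells $h_j,sh_j$ in each dimension, so that $\partial h_{j+1}=(1+s)h_j$. By equivariant cellular approximation we may assume that the map is cellular.

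Let $c_0\in C$ be a $0$-simplex. Since $S^k$ has no reduced homology below dimension $k$, there are chains $c_1,\dots,c_{k-1}\in C$ with $\partial c_{j+1}=(1+s)c_j$. Map these chains to $C(\Sigma)$ by Proposition~\ref{pro:product}, and then to $S^{k-2}$. For $j\le k-2$ write the image of $c_j$ as $\alpha_jh_j+\beta_j\,sh_j$. Then $\alpha_0+\beta_0=1$, and the relations between the $c_j$ give $\alpha_j+\beta_j=1$ for all $j\le k-2$. But the image of $c_{k-1}$ is zero, and so $\alpha_{k-2}+\beta_{k-2}=0$. This is a contradiction.
\end{proof}

\section{Proof of Proposition~\ref{pro:family}, I: few classes survive}

We first use the independence of the labels.

\begin{lemma}\label{lem:translate}
Let $t$ be a labelling.
\begin{enumerate}
\item[(i)] For $a\le b$, the rank $\rho(a,b)$ of the natural map $H_\xi^a(I(t))\to H_\xi^b(I(t))$ depends neither on $t$ nor on $\xi\in\F^k$.
\item[(ii)] The ideal $I(t)$ contains a polynomial $P$ of degree at most $(\frac12-\eta)N$ with $P(0)=1$.
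\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:translate}]
Let $t'$ be any labelling and let $\xi\in\F^k$. There is an automorphism $\varphi$ of $\K$ over $\F$ with $\varphi(t'(w))=t(w)+\xi_i$ for all $i$ and all $w\in W_i$. Let $P^\varphi$ be obtained by applying $\varphi$ to the coefficients of $P$. Then
\[
P(x)\longmapsto P^\varphi(x+\xi)
\]
is a semilinear, degree-preserving bijection from $I(t')$ to $I(t)$. It matches the multiples of $x_i-\xi_i$ with the multiples of $x_i$. This proves (i).

For (ii), take $t'(w)=z_w$, and let $P\in I(t')$ be the polynomial in the hypothesis of Theorem~\ref{thm:BU}. Since $\F$ is infinite, we can choose $\xi$ with $P(\xi)\ne0$. The image of $P$ takes the value $\varphi(P(\xi))\ne0$ at the origin, and we rescale it.
\end{proof}

Note that $\rho(a,b)$ is nondecreasing in $a$ and nonincreasing in $b$. The complexes involved can have dimension of order $N^k$. The next lemma shows that $\rho(a,b)$ is nevertheless bounded when $b-a$ is proportional to $N$.

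\begin{lemma}\label{lem:rank}
If $0\le a\le b<N$, then $\rho(a,b)\le\big(2N/(b-a+1)\big)^k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Fix a labelling $t$, put $I=I(t)$, and choose $A\subseteq\F$ with $|A|=b-a+1$. Let $V$ consist of the polynomials in $I$ of degree at most $b$, and let $V_i$ consist of those divisible by $\prod_{\alpha\in A}(x_i-\alpha)$. Then $\dim\Kos(V)\le2^kN^k$.

For $\xi\in A^k$ put
\[
G_\xi=\prod_{i=1}^k\ \prod_{\alpha\in A\setminus\{\xi_i\}}\frac{x_i-\alpha}{\xi_i-\alpha}.
\]
It has degree $b-a$, and $G_\xi(\xi)=1$. Multiplication by $G_\xi$ is a chain map $\Kos_\xi^a(I)\to\Kos(V)$. For each $\xi'\in A^k$, inclusion is a chain map $\Kos(V)\to\Kos_{\xi'}^b(I)$.

Consider the composite of these two maps. If $\xi'=\xi$, then it induces the natural map, by Observation~\ref{obs:mult}. If $\xi'\ne\xi$, then $G_\xi$ is divisible by $x_i-\xi'_i$ for some $i$, and the composite induces zero, by Observation~\ref{obs:null}. So the direct sum of the natural maps
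\[
\bigoplus_{\xi\in A^k}H_\xi^a(I)\longrightarrow\bigoplus_{\xi\in A^k}H_\xi^b(I)
\]
factors through the homology of $\Kos(V)$. By Lemma~\ref{lem:translate} its rank is $|A|^k\rho(a,b)$, and hence $|A|^k\rho(a,b)\le2^kN^k$.
\end{proof}

\begin{lemma}\label{lem:degrees}
There are integers $(\frac12-\eta)N\le a_0<a_1<\dots<a_{k-1}\le(N-2k-1)/2$, with consecutive differences at least $4k$, such that
\begin{equation}\label{eq:stable}
\rho(a_j-2k,\,a_{j+1}+2k)=\rho(a_j+2k,\,a_{j+1}-2k)\qquad(0\le j\le k-2).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:degrees}]
Let $h=\floor{\eta N/(2k)}$. For integers $u$ with $0\le u\le h/(8k)$ put
\[
a_j(u)=\floor{(\tfrac12-\eta)N}+(j+1)h+(-1)^j\,2ku .
\]
For large $N$ these numbers lie between $(\frac12-\eta)N$ and $(\frac12-\frac\eta4)N$, and $a_{j+1}(u)-a_j(u)\ge h/2$. So they satisfy the required inequalities.

For each $j$ the sequence $u\mapsto\rho(a_j(u),a_{j+1}(u))$ is monotone, since its two arguments move in opposite directions. By Lemma~\ref{lem:rank} its values are at most $(4N/h)^k$, which stays bounded as $N\to\infty$. The number of available values of $u$ tends to infinity. Hence for large $N$ there is a $u$ such that all $k-1$ sequences are constant on $\{u-1,u,u+1\}$. The numbers $a_j=a_j(u)$ then satisfy~\eqref{eq:stable}.
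\end{proof}

\section{Proof of Proposition~\ref{pro:family}, II: the obstructions vanish}

Fix $a_0,\dots,a_{k-1}$ as in Lemma~\ref{lem:degrees}. For $0\le j\le k-2$ and an ideal $I$, let $L^j(I)$ be the image of the natural map $H^{a_j}(I)\to H^{a_{j+1}}(I)$. It is a graded vector space.

\begin{lemma}\label{lem:local}
If $\tau'\subseteq\tau$ are simplices of $\mathcal T$, then the natural map $L^j(I(\tau'))\to L^j(I(\tau))$ is an isomorphism.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Choose a labelling $t$ that extends $t_{\tau'}$, and hence also $t_\tau$. Let $I$ be either of $I(\tau')$ and $I(\tau)$. Then $I(t)\subseteq I$, and it suffices to show that $L^j(I(t))\to L^j(I)$ is an isomorphism in both cases.

Let $G$ be the product of the factors $1-x_i/t(w)$, over all $i$ and all $w\in W_i$ that are not settled on the simplex in question. Then $G$ has degree at most $2k$, $G(0)=1$, and $G\cdot I\subseteq I(t)$.

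Write $(a,b)=(a_j,a_{j+1})$ and $R=\rho(a,b)=\dim L^j(I(t))$. By~\eqref{eq:stable} and monotonicity, $R=\rho(a+2k,b)=\rho(a,b+2k)$. By Observation~\ref{obs:mult}, the composite
\[
H^a(I)\xrightarrow{\ G\ }H^{a+2k}(I(t))\longrightarrow H^b(I(t))\longrightarrow H^b(I)
\]
is the natural map. Hence $\dim L^j(I)\le\rho(a+2k,b)=R$. Likewise the composite
\[
H^a(I(t))\longrightarrow H^b(I)\xrightarrow{\ G\ }H^{b+2k}(I(t))
\]
is the natural map. Hence $L^j(I(t))\to L^j(I)$ has rank at least $\rho(a,b+2k)=R$. So this map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:family}]
By Lemma~\ref{lem:local}, for each $j$ the spaces $L^j(I(\tau))$ form a local system on $S^k$. Since $k\ge2$, the sphere is simply connected. So we may identify all these spaces with a single graded space $L^j$, in such a way that the natural maps become the identity. Let $L_j$ be the part of $L^j$ in homological degree $j$. The augmentation commutes with the natural maps, so it is well defined on $L_0$.

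We construct $\Phi$ on the $j$-skeleton for $j=1,\dots,k-1$, with $\Phi(\tau)\in\Kos^{a_j}(I(\tau))$. The proposition then holds with $a=a_{k-1}$.

\medskip
\noindent{\sc Step 1.} \emph{The $1$-skeleton.}
By Lemma~\ref{lem:translate}(ii) there is a class $\ell\in L_0$ with augmentation $1$. For each $0$-simplex $v$ choose $\Phi(v)\in\Kos^{a_0}(I(v))$, of homological degree $0$, that represents $\ell$. If $\tau$ is an edge with ends $v$ and $v'$, then $\Phi(v)+\Phi(v')$ represents $\ell+\ell=0$. So it is a boundary in $\Kos^{a_1}(I(\tau))$, and we let $\Phi(\tau)$ be a $1$-chain with this boundary.

\medskip
\noindent{\sc Step 2.} \emph{From the $j$-skeleton to the $(j+1)$-skeleton, for $1\le j\le k-2$.}
For each $(j+1)$-simplex $\tau$, the element $\Phi(\partial\tau)$ is a $j$-cycle of $\Kos^{a_j}(I(\tau))$. Let $o(\tau)\in L_j$ be its class in $H^{a_{j+1}}(I(\tau))$. Since $\partial^2=0$, the function $o$ is a simplicial $(j+1)$-cocycle on $\mathcal T$ with values in $L_j$. Since $0<j+1<k$, it is the coboundary of a $j$-cochain $o'$.

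For each $j$-simplex $\tau'$, add to $\Phi(\tau')$ a $j$-cycle of $\Kos^{a_j}(I(\tau'))$ that represents $o'(\tau')$. Such a cycle exists by the definition of $L^j$. The modified $\Phi$ is still a chain map on the $j$-skeleton, it is unchanged on $0$-simplices, and its cocycle $o$ is zero. So for each $(j+1)$-simplex $\tau$ we can choose a $(j+1)$-chain $\Phi(\tau)\in\Kos^{a_{j+1}}(I(\tau))$ with boundary $\Phi(\partial\tau)$.
\end{proof}

\section{Proof of Proposition~\ref{pro:product}}

Let $U$ be the space of all $\K$-valued functions on facets, and let $Z\subseteq U$ consist of the functions that vanish on $X\cup sX$. A \emph{line in direction $i$} is a set of $N$ facets that agree outside $W_i$. Let $Z_i$ consist of the functions in $Z$ whose sum over every line in direction $i$ is zero. The augmentation of $U\otimes\Lambda$, and of its subcomplex $\Kos(Z)$, sends a function to the sum of its values.

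We let $s$ act on functions by $s\zeta=\zeta\circ s$, on $\Lambda$ by $se_i=e_{s(i)}$, and on polynomials by $(sP)(x_1,\dots,x_k)=P(x_{s(1)},\dots,x_{s(k)})$. This gives involutions of $\Kos(Z)$ and of $\Kos^a(\K[x])$. Since $t_{-\tau}=t_\tau\circ s$, we have
\begin{equation}\label{eq:mirror}
(sP)(t_\tau(\sigma))=P(t_{-\tau}(s\sigma))
\end{equation}
for every facet $\sigma$ whose vertices are settled on $\tau$.

\begin{proof}[Proof of Proposition~\ref{pro:product}]
We divide the proof into four steps. Throughout, $\tau$ is a simplex of $\mathcal T$ of dimension at most $k-1$. We call an augmented complex \emph{acyclic} if the augmentation induces an isomorphism from its total homology to $\K$.

\medskip
\noindent{\sc Step 1.} \emph{Interpolation weights.}
Let $M_i(\tau)$ be the space of functions $\mu:W_i\to\K$ that are supported on the vertices settled on $\St(\tau)$ and satisfy
\[
\sum_{w}\mu(w)\,t_\tau(w)^p=0\qquad(1\le p\le2a).
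\]
Let $M_i'(\tau)$ be the subspace on which also $\sum_w\mu(w)=0$. At least $N-2k\ge2a+1$ vertices of $W_i$ are settled on $\St(\tau)$, and their labels are distinct. By the Vandermonde determinant, $M_i'(\tau)$ has codimension exactly one in $M_i(\tau)$. By the K\"unneth formula, the subcomplex
\[
\mathcal M(\tau)=\bigotimes_{i=1}^k\big(M_i(\tau)\oplus M_i'(\tau)e_i\big)\subseteq U\otimes\Lambda
\]
is therefore acyclic. If $\tau'\subseteq\tau$, then $\St(\tau')\supseteq\St(\tau)$, and so $\mathcal M(\tau')\subseteq\mathcal M(\tau)$. Also $s\mathcal M(\tau)=\mathcal M(-\tau)$.

Let $\mu e_J\in\mathcal M(\tau)$, and let $Q$ have degree at most $2a$. The definitions give the following property.

\smallskip
\noindent$(*)$ \emph{The function $\sigma\mapsto Q(t_\tau(\sigma))\,\mu(\sigma)$, taken to be zero off the support of $\mu$, has total sum $Q(0)\sum_\sigma\mu(\sigma)$. Its sum over every line in direction $i$ is zero if $i\in J$ or if $x_i$ divides $Q$.}

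\medskip
\noindent{\sc Step 2.} \emph{Multiplying by the mirror image.}
Let $C(\tau)\subseteq C$ be the chain complex of the simplex $\tau$, and put
\[
\mathcal A(\tau)=C(\tau)\otimes C(-\tau)\otimes\mathcal M(\tau).
\]
These complexes are acyclic, and $\mathcal A(\tau')\subseteq\mathcal A(\tau)$ if $\tau'\subseteq\tau$. The rule $s(\alpha\otimes\beta\otimes\mu)=\beta\otimes\alpha\otimes s\mu$ defines an involution that maps $\mathcal A(\tau)$ onto $\mathcal A(-\tau)$. Define
\[
\Psi_\tau(\alpha\otimes\beta\otimes\mu)=\big(\Phi(\alpha)\cdot s\Phi(\beta)\big)(t_\tau)\cdot\mu .
\]
Here the first product is taken in $\K[x]\otimes\Lambda$. Its polynomial coefficients, which have degree at most $2a$, are then evaluated at the points $t_\tau(\sigma)$, and the result is multiplied by $\mu$ in $U\otimes\Lambda$.

We claim that $\Psi_\tau$ takes values in $\Kos(Z)$. Let $\sigma$ be a facet in the support of $\mu$, so that its vertices are settled on $\tau$. The coefficients of $\Phi(\alpha)$ lie in $I(\tau)$, so they vanish at $t_\tau(\sigma)$ if $\sigma\in X$. The coefficients of $\Phi(\beta)$ lie in $I(-\tau)$, so by~\eqref{eq:mirror} those of $s\Phi(\beta)$ vanish at $t_\tau(\sigma)$ if $\sigma\in sX$. Thus all coefficients of the product lie in $Z$. If $e_i$ occurs in a term of the product, then it comes from one of the three factors, and $(*)$ shows that the coefficient of that term lies in $Z_i$. This proves the claim.

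Since $\partial$ is a derivation, $\Psi_\tau$ is a chain map, and by $(*)$ it preserves the augmentation. If $\tau'\subseteq\tau$, then $\Psi_\tau$ restricts to $\Psi_{\tau'}$. Finally, \eqref{eq:mirror} and the commutativity of the products give $s\Psi_\tau=\Psi_{-\tau}s$.

\medskip
\noindent{\sc Step 3.} \emph{An equivariant chain map $C\to\Kos(Z)$.}
We choose chains $\Delta(\tau)\in\mathcal A(\tau)$ by induction on $\dim\tau$, treating one simplex from each antipodal pair and putting $\Delta(-\tau)=s\Delta(\tau)$. If $\dim\tau=0$, we take a $0$-chain with augmentation $1$. Otherwise $\Delta(\partial\tau)$ is a cycle of $\mathcal A(\tau)$, with augmentation zero if $\dim\tau=1$. By acyclicity we can choose $\Delta(\tau)$ with $\partial\Delta(\tau)=\Delta(\partial\tau)$.

By Step 2, the rule $\tau\mapsto\Psi_\tau(\Delta(\tau))$ is an augmentation-preserving chain map $C\to\Kos(Z)$ that commutes with $s$. Its image lies in homological degrees at most $k-1$.

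\medskip
\noindent{\sc Step 4.} \emph{From $\Kos(Z)$ to $C(\Sigma)$.}
For a facet $\sigma=(w_1,\dots,w_k)$ put $\sigma_J=\{w_i:i\in J\}$. For $|J|\le k-1$ and $\zeta\in Z_J$ define
\[
\zeta e_J\longmapsto\sum_\sigma\zeta(\sigma)\,[\sigma\setminus\sigma_J,\sigma].
\]
Since $\zeta$ vanishes on $X\cup sX$, this is a $|J|$-chain of $C(\Sigma)$. We compute its boundary using~\eqref{eq:cube}. The terms $[(\sigma\setminus\sigma_J)\cup w_i,\sigma]$ for $i\in J$ add up to the image of $\partial(\zeta e_J)$. The cell $[\sigma\setminus\sigma_J,\sigma\setminus w_i]$ depends only on the line through $\sigma$ in direction $i$, and so these terms cancel because $\zeta\in Z_i$. Thus we have a chain map in degrees at most $k-1$. It preserves the augmentation and commutes with $s$. Composing it with the map of Step~3 completes the proof.
\end{proof}

\section{Concluding remarks}

For $d\ge2$ the exact formula in Conjecture~\ref{con:hill} remains open, and so does the exact value in Theorem~\ref{thm:partite} when some parts are odd. For a part of size $2r+1$, our lower bound has the factor $r^2-\frac14$ where the upper bound has $r^2$. The slack $\eta$ in Theorem~\ref{thm:BU} is not responsible for these gaps, since it disappears when the number of copies of each vertex tends to infinity. What determines our bounds is the number of conditions spent on facets that contain two copies of the same vertex. A cheaper way of excluding those facets would improve them.

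Corollary~\ref{cor:sylvester} concerns only the most balanced Radon partitions. The conjecture of Eckhoff, Linhart and Welzl predicts more generally that for every $j$ the uniform measure minimizes the probability that the dependence has at least $j$ coefficients of each sign. We do not know whether Theorem~\ref{thm:BU} can be adapted to prove this.

\begin{thebibliography}{99}

\bibitem{Balko} M.~Balko, \emph{Proof of the Harary--Hill conjecture: an exposition}, arXiv:2610.34444 (2026).

\bibitem{Flores} A.~Flores, \emph{\"Uber $n$-dimensionale Komplexe, die im $R_{2n+1}$ absolut selbstverschlungen sind}, Ergeb. Math. Kolloq. \textbf{6} (1933/34), 4--7.

\bibitem{HH} F.~Harary and A.~Hill, \emph{On the number of crossings in a complete graph}, Proc. Edinburgh Math. Soc. \textbf{13} (1963), 333--338.

\bibitem{HNS} A.~Hubard, C.~S.~Ndiaye and O.~Sol\'e-Pi, \emph{Crossing numbers of simplicial complexes}, arXiv:2610.21017 (2026).

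\bibitem{vK} E.~R.~van Kampen, \emph{Komplexe in euklidischen R\"aumen}, Abh. Math. Sem. Univ. Hamburg \textbf{9} (1932), 72--78.

\bibitem{Mat} J.~Matou\v sek, \emph{Using the Borsuk--Ulam Theorem}, Springer, 2003.

\bibitem{Moon} J.~W.~Moon, \emph{On the distribution of crossings in random complete graphs}, J. Soc. Indust. Appl. Math. \textbf{13} (1965), 506--510.

\bibitem{OA1} OpenAI, \emph{The crossing number of complete graphs}, preprint, github.com/openai/math (2026).

\bibitem{OA2} OpenAI, \emph{The crossing number of complete bipartite graphs}, preprint, github.com/openai/math (2026).

\bibitem{Salazar} G.~Salazar, \emph{The proof of the Harary--Hill conjecture: a detailed exposition and an extension to rotation systems}, arXiv:2611.03515 (2026).

\bibitem{SS} M.~Schaefer and D.~\v Stefankovi\v c, \emph{Crossing numbers of complete graphs: the independent odd crossing number}, arXiv:2611.21516 (2026).

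\bibitem{SW} E.~Streltsova and U.~Wagner, \emph{Sublevels in arrangements and the spherical arc crossing number of complete graphs}, arXiv:2504.07770 (2025).

\bibitem{WW} U.~Wagner and P.~Wild, \emph{Coboundary expansion, equivariant overlap, and crossing numbers of simplicial complexes}, Israel J. Math. \textbf{256} (2023).

\bibitem{Walker} J.~W.~Walker, \emph{A homology version of the Borsuk--Ulam theorem}, Amer. Math. Monthly \textbf{90} (1983), 466--468.

\bibitem{Wendel} J.~G.~Wendel, \emph{A problem in geometric probability}, Math. Scand. \textbf{11} (1962), 109--111.

\end{thebibliography}

\end{document}
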